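\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bb}{\mathbf b}
\newcommand{\K}{\mathsf K}
\newcommand{\I}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\Lin}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathtt D}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Quasi-periodic waves for ideal and non-resistive MHD]{Large amplitude quasi-periodic waves for the ideal and the non-resistive MHD systems in any dimension}
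\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct time quasi-periodic solutions of the forced ideal MHD equations on $\T^d$, for any $d\ge2$ and any number of frequencies. The force is real analytic with zero average, oscillates with frequency vector $\lambda\omega$ and has amplitude up to $\e_0\lambda^2$. It is not required to have any symmetry, and the mean magnetic field satisfies no arithmetic condition. For most $\omega$ we obtain analytic solutions, whose velocity and magnetic fluctuations can both be arbitrarily large. The result also holds for the viscous non-resistive system, with bounds uniform in the viscosity. For analytic forces this settles the three problems left open by Ciampa, Montalto and Terracina: the inviscid case, the three-dimensional case and the case of arbitrarily many frequencies. The proof is a Nash--Moser scheme in Lagrangian variables. The linearized operator is not self-adjoint and its singular sites are not separated. We invert it by a multiscale analysis based on a new count of the resonant sites.
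\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the incompressible magnetohydrodynamics (MHD) equations without resistivity on $\T^d=(\R/2\pi\Z)^d$, $d\ge2$:
\begin{equation}\label{mhd}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+b\cdot\nabla b+\mathbf f(t,x),\\
\partial_tb+u\cdot\nabla b=b\cdot\nabla u,\\
\dive u=\dive b=0 .
\end{cases}
\end{equation}
Here $u$ is the velocity, $b$ the magnetic field, $p$ the total pressure, $\mathbf f$ a given force and $\nu\ge0$ the viscosity. The system is called \emph{non-resistive} when $\nu>0$ and \emph{ideal} when $\nu=0$. In the whole space, small localized perturbations of a constant magnetic field give global solutions: see \cite{BSS} for the ideal case and \cite{LXZ} for the non-resistive one. The ideal result uses the fact that Alfv\'en waves traveling in opposite directions eventually separate. On the torus they keep interacting, and nothing dissipates.

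Ciampa, Montalto and Terracina \cite{CMT} used KAM methods to construct large global solutions of \eqref{mhd} for $d=2$ and $\nu=1$. Their force is $\lambda^{1+\eta}f(x+\lambda\omega t)$, with $f$ smooth, $\lambda\gg1$ and $0<\eta\ll1$, and their solutions are steady in a moving frame. They use the viscosity to decouple the linearized system into a parabolic equation and a transport equation. They leave open the ideal case, for which they point out that new ideas are needed, the case of an arbitrary number of frequencies, and the three-dimensional case.

In this paper we solve these three problems together, for analytic forces. We fix $n\ge1$, an integer $n\times d$ matrix $\K$, a bounded domain $\OO\subset\R^n$ and $c>0$, and we take
\begin{equation}\label{force}
\begin{aligned}
&\mathbf f(t,x)=\e\lambda^2f(\lambda\omega t+\K x),\qquad \omega\in\OO,\qquad f:\T^n\to\R^d,\\
&\widehat f(0)=0,\qquad \sum_{\ell\in\Z^n}e^{4c|\ell|}|\widehat f(\ell)|\le1 .
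\end{aligned}
\end{equation}
The choice $n=d$, $\K={\rm Id}$ gives the traveling waves of \cite{CMT}. A general $\K$ gives quasi-periodic traveling waves in the sense of \cite{BFMT}. If $\K x=(0,x)$ and $\omega=(\omega',\zeta)$, we get an arbitrary analytic quasi-periodic force $f(\lambda\omega't,x+\lambda\zeta t)$ in uniform translation.

\subsection{Main result}
The mode $\ell\in\Z^n$ has spatial wave vector $k(\ell):=\K^T\ell\in\Z^d$. We denote by $f_\ell$ the length of the component of $\widehat f(\ell)$ orthogonal to $k(\ell)$, and by $\|\cdot\|_S$ the norm of $H^S(\T^n)$.

\begin{thm}\label{main}
Let $\mathtt m>0$. There are $\varrho=\varrho(n,d)>0$ and $\e_0,C>0$, depending only on $d,n,\K,\OO,c,\mathtt m$, with the following property. Let $0<\e<\e_0$, $\lambda>0$, $\nu\ge0$ and $\bb\in\R^d$ satisfy $\nu+|\bb|\le\mathtt m\lambda$, and let $f$ be as in \eqref{force}. Then there is a Borel set $\OO_*\subset\OO$ with
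\begin{equation}\label{meas}
|\OO\setminus\OO_*|\le C|\log\e|^{-\varrho}
\end{equation}
such that, for every $\omega\in\OO_*$, system \eqref{mhd} has a solution
\[
u=U(\varphi),\qquad b=\bb+B(\varphi),\qquad p=P(\varphi),\qquad \varphi=\lambda\omega t+\K x .
\]
The functions $U,B,P$ are real analytic on $\T^n$, and $U,B$ have zero average. For all $S\ge0$ and $\ell\ne0$,
\begin{align}
&\|U\|_S\le C_S\lambda\e^{9/10},\qquad \|B\|_S\le C_S|\bb|\e^{9/10},\label{upper}\\
&|\widehat U(\ell)|+|\widehat B(\ell)|\ge\lambda\big(C_\ell^{-1}\e f_\ell-C_\ell\e^{9/5}\big),\label{lower1}\\
&|\widehat B(\ell)|\ge C_\ell^{-1}\e f_\ell|\bb\cdot k(\ell)|-C_\ell|\bb|\e^{9/5}.\label{lower2}
\end{align}
The constants $C_S,C_\ell$ do not depend on $\e,\lambda,\nu,\bb,f,\omega$.
\end{thm}

Some comments are in order.

\emph{Large amplitude.} Take $\e=\lambda^{\eta-1}$ with any $0<\eta<1$, so that the force has size $\lambda^{1+\eta}$, and let $\lambda\to\infty$ with $\nu\ge0$ and $\bb$ fixed. Then $\OO_*$ has asymptotically full measure and $B\to0$. If some $f_\ell$ is nonzero, then $\|U\|_S\gtrsim\lambda^\eta$. If $f_\ell\,\bb\cdot k(\ell)\ne0$ for some $\ell$, which is the non-degeneracy assumption of \cite{CMT}, then $B\neq0$. If under this assumption we instead let $\bb$ grow proportionally to $\lambda$, then $\|B\|_S\gtrsim\lambda^\eta$. The size $\lambda^2$ is the natural limit of a perturbative theory, since at that size $\lambda$ scales out of the ideal equations.

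\emph{Inviscid limit.} Let $\nu_j\to0$, with the other data fixed. By Fatou's lemma, the set of $\omega$ which belong to infinitely many of the corresponding sets $\OO_*$ also satisfies \eqref{meas}. For such $\omega$, the uniform bounds give a subsequence of viscous solutions converging, uniformly for $t\in\R$, to a quasi-periodic solution of the ideal system.

\medskip
We deduce Theorem \ref{main} from its Lagrangian version. Replacing $(u,b,p)$ by $(\lambda u,\lambda b,\lambda^2p)(\lambda t,x)$ reduces the problem to $\lambda=1$, with $\nu/\lambda$ and $\bb/\lambda$ in place of $\nu$ and $\bb$. \emph{From now on $\lambda=1$ and $\nu+|\bb|\le\mathtt m$.} On functions of $\varphi\in\T^n$ we set
\[
\nabla:=\K^T\partial_\varphi,\qquad D_\omega:=\omega\cdot\partial_\varphi,\qquad D_\bb:=\bb\cdot\nabla .
\]
The unknown is $\I=(\xi,\pi):\T^n\to\R^d\times\R$. The particle paths are $y+\xi(\omega t+\K y)$, and $\pi$ is the pressure along them. With $F:={\rm Id}+\nabla\xi$, that is $F_{ij}=\delta_{ij}+\nabla_j\xi_i$, we define
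\begin{equation}\label{F}
\F(\I):=\begin{pmatrix}
(D_\omega^2-D_\bb^2)\xi-\nu\dive\big(F^{-1}F^{-T}\nabla D_\omega\xi\big)+F^{-T}\nabla\pi-\e f(\varphi+\K\xi)\\
\det F-1
\end{pmatrix}.
\end{equation}
The viscous operator acts on each component of $D_\omega\xi$.

\begin{thm}\label{main2}
Under the assumptions of Theorem \ref{main} with $\lambda=1$, there is a Borel set $\OO_*$ satisfying \eqref{meas} such that, for every $\omega\in\OO_*$, the map $\F$ has a real zero $\I$ with $\sum_\ell(1+|\ell|)^7e^{c|\ell|}|\widehat\I(\ell)|\le2\e^{9/10}$.
\end{thm}

There are few KAM results for fluids in two or more space dimensions. Baldi and Montalto \cite{BM} treated the 3D Euler equations with a small reversible force. For the Navier--Stokes equations see \cite{Mo}, and \cite{FM} for the inviscid limit in 2D. Large quasi-periodic traveling waves of the forced $\beta$-plane equation were constructed in \cite{BFMT}, and their stability was studied in \cite{FFM}. Small autonomous waves for the quasi-geostrophic equation were obtained in \cite{GZ}. In the inviscid problems of this list, and in \cite{CMT}, the small divisors come from a single transport operator. Quasi-periodic Euler flows without small divisors are built by gluing in \cite{CF,EPT}. We know of no earlier KAM result for ideal MHD.

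\subsection{Main ideas, novelties and strategy of the proof}
The ideal system has two transport operators, $\partial_t+(u\pm b)\cdot\nabla$. The induction equation says that they commute, and Lagrangian coordinates turn them into $D_\omega\pm D_\bb$. This formulation is classical \cite{Ne}, and is used for the Cauchy problem in \cite{LXZ}. The linearization of \eqref{F} can then be normalized to a bounded perturbation of a diagonal operator on $\Z^n$. For $\nu=0$ its small divisors are
\[
\big(\omega\cdot\ell-\bb\cdot k(\ell)\big)\big(\omega\cdot\ell+\bb\cdot k(\ell)\big).
\]
We do not decouple the two families of waves. We follow the approach of Craig--Wayne and Bourgain \cite{CW,B05}, see also \cite{BB,CM}, and construct a right inverse by induction on scales. Three difficulties arise. The singular sites fill neighborhoods of two intersecting hyperplanes, so they have no separation property. The operator is not self-adjoint. Finally, because of the pressure, it depends on the direction of the wave vector $k$, so it is not a quasi-periodic Toeplitz operator. The main task is to show that a box contains very few resonant sites, wherever it is placed.

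\medskip\noindent{\bf Large wave vectors.}
Here the direction of $k$ is almost constant on the box, and we treat it as a free parameter. For most $\omega$, a group of simultaneous resonances survives small changes of $\omega$. Finite differences in $\omega$ then show that the resonant sites lie near a curve in $\R^n$. After a bounded number of sites have been chosen, this curve no longer depends on $\omega$, and a first moment estimate gives the count (Lemma \ref{count}). The use of semi-algebraic sets and of a hierarchy of scales to eliminate parameters comes from Bourgain \cite{B07}; see also \cite{JLS,Liu,Wa}. The lemmas of \cite{B07} concern shifts of a compact torus and do not cover our situation.

\medskip\noindent{\bf Moderate wave vectors.}
Here we can afford a union bound over $k$, and we exclude pairs of distant resonances by estimating a resultant. This idea is due to Goldstein and Schlag \cite{GS}. It requires that at each scale the resonances be the roots of a polynomial of low degree, which is therefore the form of our inductive statement. In its proof, local parametrices and a random compression replace the usual Green functions on boxes.

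\subsection*{Remarks and future perspectives}
Our method needs exponential decay of the Fourier coefficients, so it does not cover the $C^\infty$ forces allowed in \cite{CMT}. The set $\OO_*$ depends on $f,\nu,\bb$. We make no claim about the stability of the solutions, or about the unforced equations.

\subsection*{Outline of the paper}
Section \ref{s2} contains two general lemmas. Section \ref{s3} describes the linearized operator and Section \ref{s4} sets up the induction. The inductive step occupies Sections \ref{s5}--\ref{s7}. The measure estimate and the proofs of the theorems are in Sections \ref{s8} and \ref{s9}.

\section{Function spaces, norms and linear operators}\label{s2}

\noindent{\bf Notations.}
Constants $C$ depend only on $d,n,\K,\OO,c,\mathtt m$. We use the sup norm on $\Z^n$, the Euclidean norm on $\Z^d$ and $\C^{d+1}$, and the operator norm on $(d+1)\times(d+1)$ blocks. We write $\Lambda_R:=\{\ell\in\Z^n:|\ell|\le R\}$, and $\one_X$ for multiplication by the indicator function of $X$. Functions on $\T^n$ are identified with their Fourier coefficients. For a sequence $g$ of vectors or blocks, and a block matrix $H$ on $\Z^n$, let
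\[
|g|_{c,p}:=\sum_\ell(1+|\ell|)^pe^{c|\ell|}|g(\ell)|,\qquad |g|_c:=|g|_{c,0},\qquad
|H|_c:=\sup_{\ell'}\sum_\ell e^{c|\ell-\ell'|}|H(\ell,\ell')| .
\]
These are algebra norms, and $|Hg|_c\le|H|_c|g|_c$. The sequence $e_\ell$ equals the identity block at $\ell$ and vanishes elsewhere.

\subsection{Parametrices}
\begin{defn}
An $(L,\delta)$-parametrix of $H$ at rate $c$ is a sequence of blocks $g$, supported in $\Lambda_{L^2}$, such that $|g|_c\le e^L$ and $|Hg-e_0|_c\le\delta$.
\end{defn}
This property is preserved if $L$ or $\delta$ increases, or if $c$ decreases. The next lemma builds a parametrix from local information.

\begin{lem}\label{coupling}
Let $0<c''<c'$, $1\le w\le R/2$, $A\ge1$ and $2A|H|_{c'}\le e^{c'w}$. Let $S\subset\Lambda_{R/2}$ have at most $M$ points. Assume that for every $\ell\in\Lambda_{R/2}$ there is $g_\ell$ such that:
\begin{itemize}
\item[(a)] if $\ell\notin S$, then $g_\ell$ is supported in $\Lambda_R$, $|g_\ell(\ell+\cdot)|_{c'}\le A$ and $|(Hg_\ell-e_\ell)(\ell+\cdot)|_{c'}\le\frac12$;
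\item[(b)] if $\ell\in S$, then $|g_\ell|_0\le A$ and $Hg_\ell=e_\ell$ on $\Lambda_R$.
\end{itemize}
Then there is $g$ supported in $\Lambda_R$ with
\[
|g|_{c''}\le2Ae^{c'(2M+1)w},\qquad |Hg-e_0|_{c''}\le e^{c'(2M+1)w-(c'-c'')R/2}.
\]
\end{lem}
\begin{proof}
Let $\Sigma:=\bigcup_{\ell\in S}(|\ell|-w,|\ell|+w)\subset\R$ and
\[
\psi(x):=c'\,\big|[0,x]\setminus\Sigma\big|+c'\min\{w,\dist(x,\R\setminus\Sigma)\},
\]
where the first term is zero for $x<0$. The function $\psi$ is $c'$-Lipschitz, $\psi(0)\le c'w$ and $\psi(x)\ge c'x-2c'Mw$. Put $\|g\|:=\sum_\ell e^{\psi(|\ell|)}|g(\ell)|$. We claim that, after modifying $g_\ell$ for $\ell\in S$, every $g_\ell$ is supported in $\Lambda_R$ and satisfies
\begin{equation}\label{cols}
\|g_\ell\|\le Ae^{\psi(|\ell|)},\qquad\|Hg_\ell-e_\ell\|\le\tfrac12e^{\psi(|\ell|)}.
\end{equation}
For $\ell\notin S$ this follows from (a). For $\ell\in S$, let $I$ be the component of $\Sigma$ containing $|\ell|$, and let $X:=\{\ell':|\ell'|\in I\}\subset\Lambda_R$. The function $\psi$ takes the same value $\psi_I$ at both endpoints of $I$, and $\psi(|\ell|)=\psi_I+c'w=\max_I\psi$. We replace $g_\ell$ by $\one_Xg_\ell$, which satisfies the first bound. By (b),
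\[
H\one_Xg_\ell-e_\ell=\one_{X^c}H\one_Xg_\ell-\one_XH\one_{X^c}g_\ell .
\]
For each entry $H(\ell',\ell'')$ on the right, an endpoint of $I$ lies between $|\ell'|$ and $|\ell''|$. Hence $\psi(|\ell'|)\le\psi_I+c'|\ell'-\ell''|$. The right side thus has norm at most $A|H|_{c'}e^{\psi_I}\le\frac12e^{\psi(|\ell|)}$, which proves \eqref{cols}.

Let $G$ be the matrix with columns $g_\ell$. On sequences supported in $\Lambda_{R/2}$ we have $HG={\rm Id}+\mathcal R$ with $\|\mathcal R\|\le\frac12$. Solve $y+\one_{\Lambda_{R/2}}\mathcal Ry=e_0$ by Neumann series, so that $\|y\|\le2e^{c'w}$, and set $g:=Gy$. Then $Hg-e_0=\one_{\Lambda_{R/2}^c}\mathcal Ry$, and both estimates follow from the lower bound on $\psi$.
\end{proof}

\subsection{Semi-algebraic sets}
A set has \emph{complexity} at most $B\ge2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. In this subsection the exponents $C$ depend only on the number of variables. We use three standard facts.
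\begin{itemize}
\item A set defined by a first order formula in a fixed number of variables, involving at most $B$ polynomials of degree at most $B$, has complexity at most $B^C$ \cite[Theorem 14.16]{BPR}.
\item A set of complexity $B$ meets every line in at most $B^C$ intervals.
\item A semi-algebraic map does not increase dimension, and preserves it if its fibers are finite \cite[Chapter 5]{BPR}.
\end{itemize}

\begin{lem}\label{count}
For $n,r\ge1$ there is $C_1=C_1(n,r)\in\mathbb N$ with the following property. Let $R_1<\dots<R_{J+1}=R$, with $R_1$ large depending on $n,r,\OO$, and let $0<\delta\le R^{-C_1}$. Let $Z\subset\R^n\times\R^r\times\R\times\R$ have complexity at most $R_1$, and assume that all its fibers $Z(\omega,y,\beta)\subset\R$ are finite. Given any function $\beta:\Z^n\to\R$, set
\[
S(\omega,y):=\big\{\ell\in\Lambda_R:\ \dist\big(\omega\cdot\ell,Z(\omega,y,\beta(\ell))\big)\le\delta^2\big\}.
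\]
Then there are a Borel set $E\subset\OO$ with $|E|\le1/R$ and sets $\mathcal G_1,\dots,\mathcal G_J\subset\Lambda_R$ with
\begin{equation}\label{Gj}
\#(\mathcal G_j\cap\Lambda_x)\le R_j^{C_1}x\qquad\forall x\ge1,
\end{equation}
such that, for every $\omega\in\OO\setminus E$ and $y\in\R^r$, the inclusion $S(\omega,y)\cap\Lambda_{R_{j+1}}\subset\mathcal G_j$ holds for all but at most $C_1$ indices $j$.
\end{lem}
The sets $\mathcal G_j$ do not depend on $\omega$ or $y$.

\begin{proof}
Let $h:=n+3r+1$, and let ${\rm e}_1,\dots,{\rm e}_n$ be the standard basis of $\R^n$.

\smallskip\noindent{\sc Step 1: the exceptional set.}
For $\mathbf l=(\ell_1,\dots,\ell_h)\in\Lambda_R^h$, let $O_{\mathbf l}$ be the set of $\omega\in\R^n$ for which some $y$ has $\ell_1,\dots,\ell_h\in S(\omega,y)$. It has complexity at most $R_1^C$. Let $E$ be the set of $\omega\in\OO$ such that $\omega\in O_{\mathbf l}$ and $\omega+\delta{\rm e}_i\notin O_{\mathbf l}$ for some $\mathbf l$ and $i$. Slicing along ${\rm e}_i$ gives $|E|\le R^C\delta\le1/R$.

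\smallskip\noindent{\sc Step 2: finite differences.}
Fix $i<i'$, and let $\pr\ell:=(\ell^{(i)},\ell^{(i')})$ be the corresponding two coordinates of $\ell$. Let $\Gamma\subset\R^{2h}$ be the set of points
$\delta^{-1}(\zeta_a'-\zeta_a,\zeta_a''-\zeta_a)_{a\le h}$
such that, for some $\omega,y,y',y''$ and some reals $\beta_1,\dots,\beta_h$,
\[
\zeta_a\in Z(\omega,y,\beta_a),\qquad \zeta_a'\in Z(\omega+\delta{\rm e}_i,y',\beta_a),\qquad \zeta_a''\in Z(\omega+\delta{\rm e}_{i'},y'',\beta_a).
\]
It has complexity at most $R_1^C$ and dimension at most $n+3r+h<2h$. Set
\[
Y_{2h}:=\big(\Gamma+[-2\delta,2\delta]^{2h}\big)\cap[-R,R]^{2h}.
\]
Thicken the null set $\Gamma\cap[-2R,2R]^{2h}$ by $2\delta$ in one coordinate at a time. Each step adds at most $R^C\delta$ to the measure, so $|Y_{2h}|<2^{-2h}$. Since $\ell^{(i)}=\delta^{-1}((\omega+\delta{\rm e}_i)\cdot\ell-\omega\cdot\ell)$, the definition of $E$ gives
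\begin{equation}\label{tuples}
\omega\in\OO\setminus E,\quad \ell_1,\dots,\ell_h\in S(\omega,y)\quad\Longrightarrow\quad(\pr\ell_1,\dots,\pr\ell_h)\in Y_{2h}.
\end{equation}

\smallskip\noindent{\sc Step 3: the sets $\mathcal G_j$.}
By downward induction, let $Y_{a-1}$ be the set of $x\in\R^{a-1}$ over which the fiber of $Y_a$ contains an interval of length $\frac12$. All these sets have complexity at most $R_1^C$. Fubini's theorem gives $|Y_a|\ge\frac12|Y_{a-1}|$, hence $Y_0=\emptyset$. If $x\notin Y_{a-1}$, the fiber of $Y_a$ over $x$ contains at most $R_1^C$ integers.

Let $\mathcal H_j^{ii'}$ be the set of $(v,v')\in\Z^2$ such that $(x,v,v')\in Y_{2a}$ for some $1\le a\le h$ and some $x\in\Z^{2a-2}\setminus Y_{2a-2}$ with entries bounded by $R_j$. There are at most $R_j^C$ choices of $a$ and $x$. For each of them, at most $R_1^C$ integers $v$ satisfy $(x,v)\in Y_{2a-1}$, and each other $v$ allows at most $R_1^C$ values of $v'$. So, apart from at most $R_j^C$ exceptional values, each $v$ occurs in $\mathcal H_j^{ii'}$ with at most $R_j^C$ values of $v'$.

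Let $\mathcal G_j$ be the set of $\ell\in\Lambda_R$ with $(\ell^{(i)},\ell^{(i')})\in\mathcal H_j^{ii'}$ for all $i<i'$. To count its points in $\Lambda_x$, consider the first coordinate of $\ell$, if any, whose value is not exceptional for any pair. It has at most $3x$ values, and all the other coordinates then have at most $R_j^C$ values. This proves \eqref{Gj}.

\smallskip\noindent{\sc Step 4: the inclusion.}
Fix $\omega\notin E$, $y$ and a pair $i<i'$. As long as it is possible, choose $\ell_a\in S(\omega,y)$ of minimal norm subject to $(\pr\ell_1,\dots,\pr\ell_a)\notin Y_{2a}$. By \eqref{tuples}, fewer than $h$ points are chosen. Discard the indices $j$ for which some $|\ell_a|$ lies in $(R_j,R_{j+1}]$. Over all pairs we discard at most $n^2h$ indices.

Let $j$ be a remaining index, and let $a$ be the first integer for which $\ell_a$ does not exist or $|\ell_a|>R_{j+1}$. Then $x:=(\pr\ell_1,\dots,\pr\ell_{a-1})$ is not in $Y_{2a-2}$ and has entries bounded by $R_j$. By minimality, every $\ell\in S(\omega,y)\cap\Lambda_{R_{j+1}}$ satisfies $(x,\pr\ell)\in Y_{2a}$. So $\pr\ell\in\mathcal H_j^{ii'}$ for every pair, that is, $\ell\in\mathcal G_j$.
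\end{proof}

\section{The linearized operator}\label{s3}

Let $c\le c'\le2c$, and let $\omega$ vary in a bounded complex neighborhood of $\OO$. We have
\[
f(\varphi+\K\xi)=\sum_\ell\widehat f(\ell)e^{i\ell\cdot\varphi}e^{ik(\ell)\cdot\xi}.
\]
By \eqref{force} and the algebra property, $\F$ is therefore holomorphic and uniformly bounded from a fixed small ball in the norm $|\cdot|_{c',7}$ to the norm $|\cdot|_{c',4}$. Also $|\F(0)|_{c'}\le\e$.

Some components of the equation $\F=0$ follow from the others. Let $\Pi$ be the projection which removes the mode $\ell=0$ from the first component, and all modes with $k(\ell)=0$ from the second. We solve $\Pi\F=0$, and recover $\F=0$ in Section \ref{s9}.

We linearize using a good unknown in the sense of Alinhac \cite{Al}. With $\mathsf g:=F^{-T}\nabla\pi$, set
\begin{equation}\label{L}
\Lin(v,q):=d\F(\I)[v,\,q+\mathsf g\cdot v].
\end{equation}
The variation of $F^{-T}\nabla\pi$ in this direction is
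\[
-F^{-T}(\nabla v)^T\mathsf g+F^{-T}\nabla(q+\mathsf g\cdot v)=F^{-T}\nabla q+F^{-T}(\nabla\mathsf g)^Tv,
\]
which contains no derivative of $v$. The variation of $\det F$ is $\cof F:\nabla v$. Hence
\[
\Lin=\begin{pmatrix}D_\omega^2-D_\bb^2-\nu\Delta D_\omega&\nabla\\ \dive&0\end{pmatrix}+\sum_ia_i(\varphi)M_i .
\]
The sum is finite. Each $M_i$ is a matrix with a single nonzero entry. In the block $(1,1)$ this entry is $1$, $\nu\nabla^\mu$ or $\nu\nabla^\mu D_\omega$ with $|\mu|\le2$. In the blocks $(1,2)$ and $(2,1)$ it is some $\nabla_j$, and the block $(2,2)$ is zero. The coefficients $a_i$ are holomorphic in $(\I,\omega)$ and
\begin{equation}\label{ai}
|a_i(\I)|_{c',4}\le C(\e+|\I|_{c',7}),\qquad|a_i(\I)-a_i(\I')|_{c',4}\le C|\I-\I'|_{c',7}.
\end{equation}

We call $z=(\theta,k)\in\C\times\Z^d$ a \emph{point}, and we write
\[
z+\ell:=(\theta+\omega\cdot\ell,\,k+k(\ell)).
\]
The symbol $M_i(z)$ is obtained by the substitution $D_\omega\to i\theta$, $\nabla\to ik$. With $\langle k\rangle:=(1+|k|^2)^{1/2}$, define
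\[
\sigma(z):=(\bb\cdot k)^2-\theta^2+i\nu|k|^2\theta,\qquad W(z):=\sigma(\theta-i,k),
\]
\[
\mathsf A:=\begin{pmatrix}W^{-1}{\rm Id}&0\\0&\langle k\rangle^{-1}\end{pmatrix},\quad
\mathsf B:=\begin{pmatrix}{\rm Id}&0\\0&W\langle k\rangle^{-1}\end{pmatrix},\quad
H^0:=\begin{pmatrix}\sigma W^{-1}{\rm Id}&ik\langle k\rangle^{-1}\\ ik^T\langle k\rangle^{-1}&\one_{k=0}\end{pmatrix}.
\]
The normalized operator $H=H(\omega,z)$ is the matrix
\begin{equation}\label{H}
H(\ell,\ell'):=H^0(z+\ell)\,\delta_{\ell\ell'}+\sum_i\widehat a_i(\ell-\ell')\,\mathsf A(z+\ell)M_i(z+\ell')\mathsf B(z+\ell').
\end{equation}
Shifting both indices by $\ell_0$ is the same as replacing $z$ by $z+\ell_0$. So a parametrix at the point $z+\ell_0$ gives, after translation, an approximate solution of $H(\omega,z)g=e_{\ell_0}$. The entry $\one_{k=0}$ is removed by $\Pi$, hence
\begin{equation}\label{HL}
\Pi H(\omega,0)=\Pi\mathsf A\Lin\mathsf B .
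\end{equation}

We also need a version of $H$ with frozen direction, $H^\sharp(\omega,\theta,\beta,\mathbf e,\gamma)$, where $\beta\in\R$, $\mathbf e\in\R^d$ and $\gamma\ge0$. It is obtained from \eqref{H} as follows. Let $k',k''$ stand for $k+k(\ell)$ or $k+k(\ell')$. We replace
\begin{itemize}
\item the number $\bb\cdot k$ by $\beta$, keeping the shifts $\bb\cdot k(\ell)$ and $\bb\cdot k(\ell')$;
\item $k'/\langle k''\rangle$ by $\mathbf e$, $\nu|k'|^2$ by $\gamma$, and $\one_{k'=0}$ by $0$;
\item $\nu(k')^\mu$ by $\gamma\mathbf e^\mu$ if $|\mu|=2$, and by $0$ if $|\mu|<2$.
\end{itemize}
For fixed coefficients $a_i$, the entries of $H^\sharp$ are rational functions of its arguments. They have no poles for real $\omega,\theta$.

\begin{lem}\label{symbol}
Let $\omega,\omega'$ be real and $|{\rm Im}\,\theta|,|{\rm Im}\,\theta'|\le\frac14$. Keep the coefficients fixed, with $|a_i|_{c',4}\le1$.
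\begin{itemize}
\item[(i)] $|H^0|\le C$ and $|H-H^0|_{c'}\le C\max_i|a_i|_{c',4}$.
\item[(ii)] For $R\ge1$, $\big|\big(H(\omega,\theta,k)-H(\omega',\theta',k)\big)\one_{\Lambda_R}\big|_{c'}\le C(|\theta-\theta'|+R|\omega-\omega'|)$.
\item[(iii)] Let $\mathtt d$ be the distance from $\theta$ to the two roots of $\sigma(\cdot,k)$. Then $|H^0(z)^{-1}|\le C(1+\mathtt d^{-1})^2$. For real $\theta$ one has $2\mathtt d\ge\dist(\theta,\{0,\pm\bb\cdot k\})$.
\item[(iv)] Let $1\le R\le|k_0|/C$ and $|k-k_0|+|\ell|+|\ell'|\le R$. The $(\ell,\ell')$ entries of $H(\omega,\theta,k)$ and of $H^\sharp(\omega,\theta,\bb\cdot k,k_0/|k_0|,\nu|k_0|^2)$ differ by at most $CR^4|k_0|^{-1}\big(\delta_{\ell\ell'}+\sum_i|\widehat a_i(\ell-\ell')|\big)$.
\end{itemize}
\end{lem}
\begin{proof}
Let $|{\rm Im}\,\theta|\le\frac12$, $x:=1+i\theta$ and $\beta:=\bb\cdot k$. Then $W=x^2+\beta^2+\nu|k|^2x$ and ${\rm Re}\,x\ge\frac12$, so ${\rm Re}(W/x)\ge\nu|k|^2$. It follows that $\nu|k|^2|x|\le|W|$ and $|x^2+\beta^2|\le2|W|$. Therefore, uniformly in $\nu$ and $\bb$,
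\begin{equation}\label{W}
|W|\simeq(1+|\theta-\beta|)(1+|\theta+\beta|)+\nu\langle k\rangle^2(1+|\theta|).
\end{equation}
In particular $|W(z')|\le C(1+|z-z'|)^3|W(z)|$, and $\sigma$ and all the $(1,1)$ entries of the $M_i$ are bounded by $C|W|$. Thus, for $|{\rm Im}\,\theta|,|{\rm Im}\,\theta'|\le\frac12$,
\begin{equation}\label{entry}
|H^0(z)|\le C,\qquad|\mathsf A(z)M_i(z')\mathsf B(z')|\le C(1+|z-z'|)^3 .
\end{equation}
This gives (i). These functions are holomorphic in $\theta,\theta'$, so Cauchy estimates give (ii). In (iv), formula \eqref{W} shows that freezing changes $W$ by a relative error $O(R/|k_0|)$. It changes $k'/\langle k''\rangle$ by $O(R/|k_0|)$, and the $(1,1)$ symbols by $O(R|W|/|k_0|)$. The claim follows from \eqref{entry}.

For (iii), split $\C^d$ into $\C k$ and its orthogonal complement. This gives $|(H^0)^{-1}|\le C(1+|W/\sigma|)$. If $\theta_1,\theta_2$ are the roots, then $|W/\sigma|=\prod_a|\theta-i-\theta_a|/|\theta-\theta_a|\le(1+\mathtt d^{-1})^2$. With $\gamma=\nu|k|^2$, the roots are $i\gamma/2\pm(\beta^2-\gamma^2/4)^{1/2}$. Either they are purely imaginary, or they have imaginary part $\gamma/2$ and real part within $\gamma/2$ of $\pm\beta$. The last assertion follows.
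\end{proof}

\section{The multiscale setting}\label{s4}

Take $C_1=C_1(n,d+3)$ from Lemma \ref{count} and fix
\[
C_0:=\max\{C_1+6,n+1\},\quad J:=2C_0+1,\quad\mathtt a:=6(C_0+1),\quad\varrho:=\tfrac12\mathtt a^{-J},\quad\kappa:=4/\varrho .
\]
Define the integer $m_0$ by $(3/2)^{m_0}\le|\log\e|<(3/2)^{m_0+1}$. At step $m$ we use
\[
N_m:=(3/2)^{m-m_0}|\log\e|\simeq(3/2)^m,\qquad c_m:=c(1+1/m),\qquad r_m:=\exp(-m^{\kappa^2}),
\]
and we let $\rho_m$ be the largest power of $2$ not exceeding $\exp(-m^{\kappa^4})$. We also use the following quantities, whose dependence on $m$ is not displayed:
\[
R_j:=N_m^{\varrho\mathtt a^{j-1}}\ \ (j\le J+1),\qquad \D_j:=R_j^{C_0+1}=R_{j+1}^{1/6},\qquad\delta_j:=\exp(-\D_j^3)\ \ (j\le J).
\]
Thus $R_1=N_m^\varrho$ and $R_{J+1}=\sqrt{N_m}$. Step $m$ relies on three much earlier steps. For $i=1,2,3$, let $s_i=s_i(m)$ be the least $s$ with $N_s\ge m^{\kappa^i}$, and put $L_i:=\sqrt{N_{s_i}}$. Then $s_i\simeq\log m$ and $L_i\simeq m^{\kappa^i/2}$. For any fixed $C$ and large $m$,
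\begin{equation}\label{scales}
\begin{gathered}
N_m^C\le e^{L_1},\qquad 2L_1\le L_2,\qquad L_3^C+\rho_{s_3+1}^{-C}\le R_1,\\
N_m^C\exp(-N_{s_3}^\varrho)\le r_m\le e^{-10L_2},\qquad \rho_{m+1}/\rho_m\le e^{-20L_3}.
\end{gathered}
\end{equation}
We consider only steps $m\ge m_*$, where $m_*$ is a large constant independent of $\e$. We take $\e$ so small that $s_1(m_0)\ge m_*$.

A \emph{cube of generation $m$} is a half-open dyadic cube $Q\subset\R^n$ of side $\rho_m$. We denote by $Q^*$ the complex polydisc with the same center and radii $2\rho_m$. We shall construct nested Borel sets $\Omega_m\subset\OO$. On each cube $Q$ of generation $m$ meeting $\Omega_{m-1}$ we shall construct an approximate solution $\I_Q(\omega)$. For $m\le m_0$ we set $\I_Q:=0$ and
\[
\Omega_m:=\big\{\omega\in\OO:\ |\omega\cdot\ell-\varsigma\,\bb\cdot k(\ell)|\ge e^{-m_0^2}\ \ \text{for }0<|\ell|\le N_{m_0}^2,\ \varsigma\in\{0,\pm1\}\big\}.
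\]
For $\omega\in Q$, let $H_m(\omega,z)$ be the matrix \eqref{H} computed at $\I_Q(\omega)$.

\begin{defn}
A point $z$ is \emph{$m$-regular} at $\omega$ if $H_m(\omega,z)$ has a $(\sqrt{N_m},e^{-m^2})$-parametrix at rate $c_{m+1}$. For $m\ge m_0$, it is \emph{good at step $m$} if $H_m(\omega,z)$ has an $(L_2,\frac14)$-parametrix at rate $c_m$. Otherwise it is \emph{bad}.
\end{defn}

\begin{prop}\label{induction}
For $\e$ small, the construction can be carried out so that the following hold.

\smallskip\noindent$(\mathcal P1)_m$, $m\ge m_0$. For every cube $Q$ of generation $m$ meeting $\Omega_{m-1}$, the map $\I_Q$ is holomorphic on $Q^*$, real for real $\omega$, and $|\Pi\F(\I_Q)|_{c_m}\le e^{-N_m}$ on $Q^*$. If $m>m_0$ and $Q'\supset Q$ is the cube of generation $m-1$, then $|\I_Q-\I_{Q'}|_{c_m,7}\le e^{-\frac9{10}N_{m-1}}$ on $Q^*$.

\smallskip\noindent$(\mathcal P2)_m$, $m\ge m_0$. For $\omega\in\Omega_m$ and $0<|\ell|\le N_m^2$, the point $(\omega\cdot\ell,k(\ell))$ is good at step $m$.

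\smallskip\noindent$(\mathcal P3)_m$, $m\ge m_*$. Let $Q$ be a cube of generation $m+1$ meeting $\Omega_m$, and let $\theta_0\in\R$, $k\in\Z^d$. For all but at most $C_0$ indices $j\in\{1,\dots,J\}$ there is a monic polynomial $\mathsf p(\theta;\omega)$ in $\theta$ such that:
\begin{itemize}
\item its degree is at most $\D_j$, its coefficients are holomorphic in $\omega\in Q^*$, and its roots lie in $|\theta-\theta_0|<2r_m$;
\item if $\omega\in Q$, $\theta\in\C$, $|\theta-\theta_0|\le r_m$, and $\theta$ has distance at least $\delta_j$ from the roots of $\mathsf p(\cdot;\omega)$, then $(\theta,k)$ is $m$-regular at $\omega$.
\end{itemize}
Moreover, $|\Omega_{m-1}\setminus\Omega_m|\le3N_m^{-\varrho}$ for $m>m_0$.
\end{prop}

We record some consequences. By $(\mathcal P1)$, \eqref{ai} and Lemma \ref{symbol}(i),
\begin{equation}\label{stab}
|H_m-H^0|_{c_m}\le\e^{1/2},\qquad|H_m-H_s|_{c_m}\le e^{-N_s/2}\quad(s\le m).
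\end{equation}
This gives the first of the following facts. The second comes from using $e_0H^0(z)^{-1}$ as a parametrix. The third follows from $(\mathcal P3)_s$, since $2\D_j\delta_j<e^{-\D_j}$.
\begin{itemize}
\item[(F1)] If $s<m$ and $z$ is $s$-regular, then $H_m(\omega,z)$ has a $(\sqrt{N_s},\frac14)$-parametrix at rate $c_m$. In particular $z$ is good at step $m$ if $s\le s_2(m)$.
\item[(F2)] A bad point with real $\theta$ satisfies $\dist(\theta,\{0,\pm\bb\cdot k\})\le1$.
\item[(F3)] Let $\omega\in\Omega_s$, $\theta_0\in\R$ and $k\in\Z^d$. The $\theta$ in the disc $|\theta-\theta_0|\le r_s$ for which $(\theta,k)$ is not $s$-regular are covered by discs whose diameters sum to less than $\exp(-N_s^\varrho)$.
\end{itemize}

\noindent{\sc The initial steps.}
Property $(\mathcal P1)_{m_0}$ holds because $\e=e^{-N_{m_0}}$. Let $\omega\in\Omega_{m_0}$ and $0<|\ell|\le N_{m_0}^2$. By Lemma \ref{symbol}(iii), $|H^0(\omega\cdot\ell,k(\ell))^{-1}|\le Ce^{2m_0^2}$. By \eqref{stab}, these points are good at every step $m\ge m_0$, which gives $(\mathcal P2)_{m_0}$.

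For $m_*\le m\le m_0$ we have $|H_m-H^0|_{c_m}\le C\e\le Ce^{-N_m}$. Let $\mathsf p$ be the monic polynomial whose roots are those of $\sigma(\cdot,k)$ in $|\theta-\theta_0|<2r_m$. At the points considered in $(\mathcal P3)_m$ we have $|H^0(z)^{-1}|\le C\delta_j^{-2}\le C\exp(2N_m^{1/4})$. So $e_0H^0(z)^{-1}$ is the required parametrix.

\smallskip
For $m>m_0$, we assume $(\mathcal P1)_m$ and all the properties at earlier steps. We define $\Omega_m$ and prove $(\mathcal P2)_m$ in Section \ref{s5}. We prove $(\mathcal P3)_m$ in Section \ref{s6}. In Section \ref{s7} we deduce $(\mathcal P1)_{m+1}$, for every $m\ge m_0$.

\section{Non-resonance conditions and the number of bad sites}\label{s5}

\subsection{Elimination of double resonances}
\begin{lem}\label{double}
Assume $(\mathcal P3)_s$ and let $X:=\exp(N_s^{\varrho/2})$. For all $\omega\in\Omega_s$ outside a Borel set of measure at most $1/X$, and all $\ell$ with $4/\rho_{s+1}\le|\ell|\le X$, the following hold.
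\begin{itemize}
\item[(i)] If $z=(\theta,k)$ with $\theta$ real and $|\theta|,|k|\le X$, then $z$ or $z+\ell$ is $s$-regular.
\item[(ii)] The point $(\omega\cdot\ell,k(\ell))$ is $s$-regular.
\end{itemize}
\end{lem}
\begin{proof}
Here $\D_j,\delta_j$ refer to step $s$. Fix $k$, $\ell$, a cube $Q$ of generation $s+1$ meeting $\Omega_s$, and $\theta_0,\theta_0'\in r_s\Z\cap[-X^2,X^2]$. There are at most $X^C$ such choices. Since $J>2C_0$, some index $j$ is admissible in $(\mathcal P3)_s$ both for $(\theta_0,k)$ and for $(\theta_0',k+k(\ell))$. Let $\zeta_a(\omega)$ and $\zeta'_{a'}(\omega)$ be the roots of the two polynomials. If (i) fails with $|\theta-\theta_0|\le r_s$ and $|\theta+\omega\cdot\ell-\theta_0'|\le r_s$, then
\begin{equation}\label{near}
|\zeta_a(\omega)+\omega\cdot\ell-\zeta'_{a'}(\omega)|\le2\delta_j\quad\text{for some }a,a'.
\end{equation}
We estimate the measure of the $\omega\in Q$ satisfying \eqref{near}.

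Choose $i$ with $|\ell^{(i)}|=|\ell|$, and freeze the other coordinates of $\omega$. Use $x:=\omega\cdot\ell+\theta_0-\theta_0'$ as the variable. Every point satisfying \eqref{near} has $|x|\le1$. If there is such a point, the complex disc $|x|\le3$ corresponds to a subset of $Q^*$, because $|\ell|\ge4/\rho_{s+1}$. On this disc the resultant
\[
{\rm Res}(x):=\prod_{a,a'}\big(\zeta_a+\omega\cdot\ell-\zeta'_{a'}\big)
\]
is holomorphic. It is a product of $h\le\D_j^2$ factors of the form $x+\epsilon_{aa'}$ with $|\epsilon_{aa'}|\le1$. Thus $|{\rm Res}|\ge2^h$ on $|x|=3$. The homotopy $\prod(x+\tau\epsilon_{aa'})$, $0\le\tau\le1$, shows that ${\rm Res}$ has exactly $h$ zeros $x_1,\dots,x_h$ in the disc. By the minimum principle, $|{\rm Res}(x)|\ge3^{-h}\prod_\alpha|x-x_\alpha|$ there.

At a point satisfying \eqref{near} we have $|{\rm Res}|\le2^h\delta_j$. Hence $\min_\alpha|x-x_\alpha|\le6\delta_j^{1/h}\le6e^{-\D_j}$. By Fubini's theorem, \eqref{near} holds on a set of measure at most $12\D_j^2e^{-\D_j}\le\exp(-N_s^\varrho/2)$.

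For (ii), use the same argument with $k=0$, $\theta_0=0$ and the first polynomial replaced by $\theta$. The total measure removed is at most $X^C\exp(-N_s^\varrho/2)\le1/X$.
\end{proof}

\subsection{Counting the bad sites}
\begin{prop}\label{few}
There is a Borel set $\Omega_m\subset\Omega_{m-1}$, with $|\Omega_{m-1}\setminus\Omega_m|\le3N_m^{-\varrho}$, on which $(\mathcal P2)_m$ holds together with the following property. For every $\omega\in\Omega_m$ and $z\in\R\times\Z^d$,
\begin{equation}\label{fewbad}
\#\{\ell\in\Lambda_{R_{j+1}}:\ z+\ell\text{ is bad at step }m\}\le R_j^{C_0}
\end{equation}
for all but at most $C_0$ indices $j\in\{1,\dots,J\}$.
\end{prop}
\begin{proof}
First remove the exceptional set of Lemma \ref{double} with $s=s_2$. Here $X\ge\exp(m^{2\kappa})$, while $4/\rho_{s_2+1}\le R_1$ by \eqref{scales}. So part (ii) of that lemma applies to all $\ell$ with $N_{m-1}^2<|\ell|\le N_m^2$. The modes with $N_{m_0}^2<|\ell|\le N_{m-1}^2$ were treated in the same way at earlier steps, and the lower ones in Section \ref{s4}. By (F1), $(\mathcal P2)_m$ holds. Now let $z=(\theta,k)$.

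\smallskip\noindent{\sc The case $|k|\le\exp(N_{s_1})$.}
Let $z+\ell$ and $z+\ell'$ be bad, with $\ell,\ell'\in\Lambda_{R_{J+1}}$. By (F1), neither is $s_2$-regular. By (F2), both components of $z+\ell$ are bounded by $C\exp(N_{s_1})\le X$. Lemma \ref{double}(i) gives $|\ell-\ell'|\le R_1$. Hence \eqref{fewbad} holds for all $j$.

\smallskip\noindent{\sc The case $|k|>\exp(N_{s_1})$.}
Write $s=s_1$ and $\beta(\ell):=\bb\cdot k(\ell)$. We first describe the bad points by a semi-algebraic condition.

On each cube of generation $s$ meeting $\Omega_{s-1}$, consider $H^\sharp$ with the coefficients of step $s$. Replace $\widehat a_i(\ell)$ by zero if $|\ell|>N_s$. Otherwise replace it by its Taylor polynomial in $\omega$, of degree $\lceil N_s\rceil$, at the center of the cube. Restrict the columns to $\Lambda_{N_s}$, and call the resulting finite matrix $\widehat H$. Let $\mathbf e=k/|k|$ and $\gamma=\nu|k|^2$. For $|\ell|\le R_{J+1}$ and real $\theta'$ we have
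\begin{equation}\label{frozen}
\big|H_s(\omega,\theta',k+k(\ell))\one_{\Lambda_{N_s}}-\widehat H(\omega,\theta',\bb\cdot k+\beta(\ell),\mathbf e,\gamma)\big|_{c_{s+1}}\le\exp(-N_s^{3/4}).
\end{equation}
Indeed, the Fourier truncation costs $Ce^{-(c_s-c_{s+1})N_s}$ and the Taylor truncation costs $C4^{-N_s}$. By Lemma \ref{symbol}(iv), freezing costs $N_m^Ce^{-N_s}$.

Let $\|g\|^2:=\sum_\ell e^{2c_{s+1}|\ell|}|g(\ell)|_{\rm HS}^2$, with the Hilbert--Schmidt norm on blocks, and set
\[
\Xi(\omega,\theta',\beta,\mathbf e,\gamma):=\min_{{\rm supp}\,g\subset\Lambda_{N_s}}\Big\{e^{-2L_1-2s^2}\|g\|^2+\|\widehat Hg-e_0\|^2\Big\}.
\]
This is the minimum of a strictly convex quadratic function. By Cramer's rule, on each cube $\Xi$ is a rational function of degree at most $N_s^C$, without poles for real arguments and $\gamma\ge0$. On $\Lambda_{2N_s}$, the norms $\|\cdot\|$ and $|\cdot|_{c_{s+1}}$ are equivalent up to a factor $N_s^C\le e^{Cs}$. Evaluate $\Xi$ at the arguments of $\widehat H$ in \eqref{frozen}. Then \eqref{frozen} and \eqref{stab} give
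\begin{equation}\label{sandwich}
(\theta',k+k(\ell))\text{ is $s$-regular}\ \Longrightarrow\ \Xi\le e^{-s^2}\ \Longrightarrow\ (\theta',k+k(\ell))\text{ is good at step }m.
\end{equation}
For the second implication, note that the minimizer is a $(2L_1,\frac18)$-parametrix of $\widehat H$.

For $y=(\theta,\beta_0,\mathbf e,\gamma)\in\R^{d+3}$, let $Z(\omega,y,\beta)$ be the boundary of the set
\begin{equation}\label{fiber}
\{\zeta\in\R:\ \Xi(\omega,\theta+\zeta,\beta_0+\beta,\mathbf e,\gamma)>e^{-s^2}\}.
\end{equation}
We take it to be empty where $\Xi$ has not been defined. The fibers of $Z$ are finite. There are at most $C\rho_s^{-n}$ cubes, so by \eqref{scales} the complexity of $Z$ is at most $R_1$.

Put $\delta^2:=\exp(-N_s^\varrho)\le e^{-m^4}$, and take $y=(\theta,\bb\cdot k,k/|k|,\nu|k|^2)$ and $\beta=\beta(\ell)$. By (F3) and the first implication in \eqref{sandwich}, the set \eqref{fiber} contains no interval of length $\delta^2$. By the second implication, it contains $\omega\cdot\ell$ whenever $z+\ell$ is bad. So every bad site $\ell\in\Lambda_{R_{J+1}}$ belongs to the set $S(\omega,y)$ of Lemma \ref{count}. We apply that lemma and remove its exceptional set $E$. For all but $C_1$ indices $j$, the bad sites in $\Lambda_{R_{j+1}}$ then lie in $\mathcal G_j$.

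For $\varsigma\in\{0,\pm1\}$, the bound \eqref{Gj} gives
\[
\int_\OO\#\{\ell\in\mathcal G_j:|\omega\cdot\ell-\varsigma\beta(\ell)|\le2R_j\}\,d\omega\le\sum_{\ell\in\mathcal G_j}\frac{CR_j}{1+|\ell|}\le CR_j^{C_1+1}\log N_m .
\]
By Markov's inequality, after removing a set of measure at most $1/R_1$, each of these $3J$ counts is at most $R_j^{C_1+3}$. This last removal completes the definition of $\Omega_m$. None of the removed sets depends on $z$.

Finally, let $x_\varsigma:=|\theta-\varsigma\,\bb\cdot k|$. Discard the indices $j$ for which some $x_\varsigma$ lies in $(R_j,R_{j+1}^2]$; there are at most six of them. Let $j$ be a remaining index, and let $z+\ell$ be bad with $\ell\in\Lambda_{R_{j+1}}$. By (F2), for some $\varsigma$,
\[
|\theta-\varsigma\,\bb\cdot k+\omega\cdot\ell-\varsigma\beta(\ell)|\le1 .
\]
This excludes $x_\varsigma>R_{j+1}^2$. So $x_\varsigma\le R_j$ and $|\omega\cdot\ell-\varsigma\beta(\ell)|\le2R_j$. There are at most $3R_j^{C_1+3}\le R_j^{C_0}$ such $\ell$ in $\mathcal G_j$, which proves \eqref{fewbad}.
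\end{proof}

\section{Inversion of the linearized operator}\label{s6}

\subsection{Proof of $(\mathcal P3)_m$}
Fix $Q$, $\theta_0$, $k$ as in the statement, and a point $\omega_0\in Q\cap\Omega_m$. Let $j$ be an index for which \eqref{fewbad} holds at $\omega_0$ and $z=(\theta_0,k)$. Write $R=R_{j+1}$ and $M=R_j^{C_0}$. Let $S\subset\Lambda_R$ be the set of bad sites, so that $\#S\le M$. Consider the rectangular matrix
\[
T(\omega,\theta):=\one_{\Lambda_R}H_m(\omega,\theta,k)\one_{\Lambda_{2R}} .
\]
It has $\mathsf n\le N_m^C$ rows. By \eqref{entry}, it is holomorphic and bounded by $N_m^C$ for $|\theta-\theta_0|\le\frac18$ and $\omega$ in the polydisc of radius $\rho_m$ about $\omega_0$. So near $(\omega_0,\theta_0)$ its derivatives in $\theta$ and $\omega$ are bounded by $N_m^C$ and $N_m^C/\rho_m$. In Steps 1--4, $\|\cdot\|$ is the Euclidean operator norm. Changes of norm cost a factor $N_m^C$, which we absorb by \eqref{scales}.

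\smallskip\noindent{\sc Step 1: few small singular values.}
Let $G$ have as columns the translated parametrices of the good sites, and zero columns on $S$. Then $T(\omega_0,\theta_0)G={\rm Id}-\one_S+\mathcal R$ with $|\mathcal R|_0\le\frac14$. Hence $TG({\rm Id}+\mathcal R)^{-1}$ differs from the identity by a matrix of rank at most $(d+1)M$. It follows that all but $(d+1)M$ of the $\mathsf n$ singular values of $T(\omega_0,\theta_0)$ are at least $e^{-2L_2}$.

\smallskip\noindent{\sc Step 2: a circle without resonances.}
Apply (F3) with $s=s_3$ at the centers $\theta_0+\omega_0\cdot\ell$, $\ell\in\Lambda_R$. By \eqref{scales}, there is a circle $\mathcal C=\{|\theta-\theta_0|=r\}$, with $r_m<r<2r_m$, on which all the points $(\theta,k)+\ell$, $\ell\in\Lambda_R$, are $s_3$-regular at $\omega_0$. By (F1) and the argument of Step 1, all singular values of $T(\omega_0,\theta)$ are at least $e^{-2L_3}$ for $\theta\in\mathcal C$.

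\smallskip\noindent{\sc Step 3: compression to a square matrix.}
Let $V$ be a random matrix with independent standard complex Gaussian entries, of the size that makes $TV$ square. A fixed $T$ factors as $T'\Theta$, where $T'$ is square with the same singular values and $\Theta\Theta^*={\rm Id}$. The square matrix $\Theta V$ is again standard Gaussian. The distance from each of its columns to the span of the others is the modulus of a standard complex Gaussian, and $\|(\Theta V)^{-1}\|^2$ is at most the sum of the inverse squares of these distances. So, with probability at least $1-\mathsf n^2x^2$, each singular value of $TV$ is at least $x$ times the corresponding one of $T$.

Use this with $x=e^{-L_2}$ at $(\omega_0,\theta_0)$. Use it also with $x=e^{-6L_3}$ at the points of an $e^{-9L_3}$-net of $\mathcal C$, which has at most $e^{9L_3}$ points. With positive probability all these events occur and $\|V\|\le N_m^C$. Fix such a $V$ and put $\widetilde T:=TV$. The derivative bounds and \eqref{scales} give:
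\begin{itemize}
\item[(A)] $\|\widetilde T(\omega,\theta)^{-1}\|\le e^{9L_3}$ for all $\theta\in\mathcal C$ and $\omega\in Q^*$;
\item[(B)] for $|\theta-\theta_0|\le2r_m$, all but $(d+1)M$ singular values of $\widetilde T(\omega_0,\theta)$ are at least $e^{-4L_2}$.
\end{itemize}

\smallskip\noindent{\sc Step 4: the polynomial.}
Let $\mathsf p(\cdot;\omega)$ be the monic polynomial whose roots are the zeros of $\det\widetilde T(\omega,\cdot)$ inside $\mathcal C$, with multiplicity. By (A) and the argument principle, its degree is constant and its coefficients are holomorphic on $Q^*$.

To bound the degree, fix $\theta_1\in\mathcal C$. For $|\theta-\theta_1|\le8r_m$ we have $\|\widetilde T(\omega_0,\theta)-\widetilde T(\omega_0,\theta_1)\|\le N_m^Cr_m$. Weyl's inequality states that $|\det({\rm Id}+X)|\le\prod_i(1+\mathsf s_i)$, where $\mathsf s_i$ are the singular values of $X$. Together with (A) and (B) it gives
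\[
\Big|\frac{\det\widetilde T(\omega_0,\theta)}{\det\widetilde T(\omega_0,\theta_1)}\Big|\le(1+e^{9L_3})^{(d+1)M}\big(1+e^{4L_2}N_m^Cr_m\big)^{\mathsf n}\le e^{CML_3}.
\]
The interior of $\mathcal C$ lies in $|\theta-\theta_1|\le4r_m$. By Jensen's formula, $\deg\mathsf p\le CML_3\le\D_j$.

The function $\mathsf p\,\widetilde T^{-1}$ is holomorphic in $\theta$ inside $\mathcal C$, and $|\mathsf p|\le1$ on $\mathcal C$. If $|\theta-\theta_0|\le r_m$ and $\theta$ has distance at least $\delta_j$ from the roots, the maximum principle gives
\begin{equation}\label{Tinv}
\|\widetilde T(\omega,\theta)^{-1}\|\le e^{9L_3}\delta_j^{-\D_j}\le\exp(2\D_j^4).
\end{equation}

\smallskip\noindent{\sc Step 5: regularity.}
Let $\omega\in Q$ and let $\theta$ be as in \eqref{Tinv}. We apply Lemma \ref{coupling} to $H_m(\omega,\theta,k)$ and the set $S\cap\Lambda_{R/2}$, with
\[
c'=c_m,\qquad c''=c_{m+1},\qquad A=\exp(3\D_j^4),\qquad w=4\D_j^4/c .
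\]
For $\ell\notin S$ we keep the parametrix found at $(\omega_0,\theta_0)$. By Lemma \ref{symbol}(i),(ii) and the Cauchy estimate for the $a_i$, its error grows by at most $e^{L_2}N_m^C(r_m+\rho_{m+1}/\rho_m)\le\frac14$. So (a) holds. For $\ell\in S$ we take $g_\ell=V\widetilde T^{-1}e_\ell$, and (b) follows from \eqref{Tinv}.

Since $M=\D_j/R_j$, we have $c_m(2M+1)w\le\D_j^5$. Recall that $R=\D_j^6\le\sqrt{N_m}$. The lemma gives $g$ supported in $\Lambda_R$ with
\[
|g|_{c_{m+1}}\le e^{2\D_j^5}\le e^{\sqrt{N_m}},\qquad|H_mg-e_0|_{c_{m+1}}\le\exp\Big(\D_j^5-\frac{c\,\D_j^6}{2m(m+1)}\Big)\le e^{-m^2}.
\]
Thus $(\theta,k)$ is $m$-regular at $\omega$, and $(\mathcal P3)_m$ is proved.\qed

\subsection{The right inverse}
Let $\Pi_m:=\Pi\one_{\Lambda_{N_m^2}}$.

\begin{prop}\label{inverse}
Let $m\ge m_0$. Let $Q$ be a cube of generation $m+1$ meeting $\Omega_m$, let $Q'\supset Q$ be the cube of generation $m$, and let $\Lin(\omega)$ be the operator \eqref{L} at $\I_{Q'}(\omega)$. For $\omega\in Q^*$, the operator $\Pi_m\Lin(\omega)$ has a right inverse $\mathcal T(\omega)$ on the range of $\Pi_m$. It is holomorphic in $\omega$, its values are supported in $\Lambda_{2N_m^2}$, and $|\mathcal T(\omega)|_{c_m}\le e^{2L_2}$.
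\end{prop}
\begin{proof}
Choose $\omega_0\in Q\cap\Omega_m$. Let $G$ have as columns the translated parametrices given by $(\mathcal P2)_m$. On the range of $\Pi_m$ we have $\Pi_mH_m(\omega_0,0)G={\rm Id}+\mathcal R$ with $|\mathcal R|_{c_m}\le\frac14$. The weights $\mathsf A,\mathsf B$, computed at $\omega_0$, commute with $\Pi_m$ and are bounded by $N_m^C$ on $\Lambda_{2N_m^2}$. By \eqref{HL},
\[
\mathcal T_0:=\mathsf BG({\rm Id}+\mathcal R)^{-1}\mathsf A
\]
is a right inverse of $\Pi_m\Lin(\omega_0)$, with norm at most $N_m^Ce^{L_2}$.

The matrix $\Pi_m\Lin(\omega)\one_{\Lambda_{2N_m^2}}$ is holomorphic on $(Q')^*$, with norm at most $N_m^C$. By the Cauchy estimate and \eqref{scales},
\[
|\Pi_m\Lin(\omega)\mathcal T_0-{\rm Id}|_{c_m}\le N_m^Ce^{L_2}\rho_{m+1}/\rho_m\le\tfrac12\qquad\text{on }Q^*.
\]
We take $\mathcal T(\omega):=\mathcal T_0(\Pi_m\Lin(\omega)\mathcal T_0)^{-1}$.
\end{proof}

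\section{The Nash--Moser scheme}\label{s7}

We prove $(\mathcal P1)_{m+1}$. With $Q,Q'$ as in Proposition \ref{inverse} and $\I:=\I_{Q'}$, set
\[
(v,q):=-\mathcal T\,\Pi_m\F(\I).
\]
Replace $(v,q)(\omega)$ by its average with $\overline{(v,q)(\bar\omega)}$, where the bar is complex conjugation of functions on $\T^n$. The result is holomorphic, is real for real $\omega$, and obeys the same bounds. It still solves $\Pi_m\Lin(v,q)=-\Pi_m\F(\I)$, because $\F$, $\Lin$ and $\Pi_m$ commute with this conjugation. Define
\[
\mathsf h:=(v,\,q+\mathsf g\cdot v),\qquad\I_Q:=\I+\mathsf h .
\]
Since $c_m-c_{m+1}=c/(m(m+1))$,
\[
|\mathsf h|_{c_{m+1},7}\le m^C|\mathsf h|_{c_m}\le m^Ce^{2L_2-N_m}\le e^{-\frac9{10}N_m}.
\]
In particular, all the approximate solutions have norm at most $2\e^{9/10}$, and so stay in the domain of $\F$. By \eqref{L} and Taylor's formula,
\[
\Pi\F(\I_Q)=(\Pi-\Pi_m)\big(\F(\I)+\Lin(v,q)\big)+\mathcal Q,\qquad|\mathcal Q|_{c_{m+1}}\le Ce^{-\frac95N_m}.
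\]
The first term is supported in $|\ell|>N_m^2$ and has $|\cdot|_{c_m}$ norm at most $C$. Its $|\cdot|_{c_{m+1}}$ norm is therefore at most $Ce^{-(c_m-c_{m+1})N_m^2}\le e^{-2N_m}$. Hence $|\Pi\F(\I_Q)|_{c_{m+1}}\le e^{-\frac32N_m}=e^{-N_{m+1}}$. This completes the proof of Proposition \ref{induction}.\qed

\section{Measure estimates}\label{s8}

Let $\OO_*:=\bigcap_m\Omega_m$. Each condition in the definition of $\Omega_{m_0}$ removes a set of measure at most $Ce^{-m_0^2}$, and there are at most $CN_{m_0}^{2n}$ conditions. By Proposition \ref{induction},
\[
|\OO\setminus\OO_*|\le CN_{m_0}^{2n}e^{-m_0^2}+\sum_{m>m_0}3N_m^{-\varrho}\le CN_{m_0}^{-\varrho}=C|\log\e|^{-\varrho}.
\]
This is \eqref{meas}.

\section{Proof of Theorems \ref{main}, \ref{main2}}\label{s9}

\noindent{\sc Proof of Theorem \ref{main2}.}
Let $\omega\in\OO_*$. By $(\mathcal P1)$, the approximate solutions converge to a real $\I=(\xi,\pi)$ with $|\I|_{c,7}\le2\e^{9/10}$ and $\Pi\F(\I)=0$. It remains to check the components removed by $\Pi$.

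For each $\varphi$, the map $y\mapsto y+\xi(\varphi+\K y)$ is a diffeomorphism of $\T^d$ close to the identity. So $\det F(\varphi+\K y)$ has average $1$ in $y$. This says that $\det F-1$ has no modes with $k(\ell)=0$. Hence $\det F=1$.

The map $\Phi(\varphi):=\varphi+\K\xi(\varphi)$ is an analytic diffeomorphism of $\T^n$. Its Jacobian is
\[
\det({\rm Id}_n+\K\,\partial_\varphi\xi)=\det({\rm Id}_d+\partial_\varphi\xi\,\K)=\det F=1 .
\]
So $f\circ\Phi$ has zero average. By the Piola identity, $F^{-T}\nabla\pi=\dive(\pi\cof F)$ has zero average too. The remaining terms in the first component of \eqref{F} are derivatives. That component is constant and has zero average, so it vanishes.\qed

\medskip\noindent{\sc Proof of Theorem \ref{main}.}
By scaling we may take $\lambda=1$. Define
\[
U:=(D_\omega\xi)\circ\Phi^{-1},\qquad B:=(D_\bb\xi)\circ\Phi^{-1},\qquad P:=\pi\circ\Phi^{-1}.
\]
These functions are analytic. Since $\Phi$ preserves the measure, $U$ and $B$ have zero average. The bounds \eqref{upper} follow from $\|\xi\|_{C^S}\le C_S\e^{9/10}$.

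Let $\mathsf X(t,y):=y+\xi(\omega t+\K y)$. Since $\omega t+\K\mathsf X=\Phi(\omega t+\K y)$, the fields $u,b$ of the statement satisfy
\[
u(t,\mathsf X)=\partial_t\mathsf X,\qquad b(t,\mathsf X)=\bb\cdot\nabla_y\mathsf X .
\]
The maps $\mathsf X(t,\cdot)$ preserve volume, so $u$ and $b$ are divergence free. Under composition with $\mathsf X$, the operators $\partial_t+u\cdot\nabla$, $b\cdot\nabla$, $\nabla$ and $\Delta$ become $D_\omega$, $D_\bb$, $F^{-T}\nabla$ and $\dive(F^{-1}F^{-T}\nabla\,\cdot\,)$. The induction equation becomes the identity $D_\omega D_\bb\xi=D_\bb D_\omega\xi$. The momentum equation becomes the first component of $\F(\I)=0$. Thus $(u,b,p)$ solves \eqref{mhd}.

For the lower bounds, fix $\ell\ne0$ and write $k=k(\ell)$, $\sigma=\sigma(\omega\cdot\ell,k)$. Expanding \eqref{F} at $\I=0$ gives
\[
\sigma\widehat\xi(\ell)+ik\,\widehat\pi(\ell)=\e\widehat f(\ell)+O(\e^{9/5}).
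\]
Projecting orthogonally to $k$, we get $|\sigma||\widehat\xi(\ell)|\ge\e f_\ell-C\e^{9/5}$. Moreover,
\[
\widehat U(\ell)=i\,\omega\cdot\ell\ \widehat\xi(\ell)+O(\e^{9/5}),\qquad\widehat B(\ell)=i\,\bb\cdot k\ \widehat\xi(\ell)+O(|\bb|\e^{9/5}).
\]
Finally $|\sigma|\le C_\ell(|\omega\cdot\ell|+|\bb\cdot k|)$, and in particular $|\sigma|$ is bounded in terms of $\ell$. The bounds \eqref{lower1} and \eqref{lower2} follow.\qed

\end{document}
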